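# The cohomology of $BPU_n$ in all degrees: squarefree $n$, reduction to prime powers, and the period–index problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the integral cohomology ring of $BPU_n$ and the Chow ring of $BPGL_n$, in all degrees, for every squarefree $n$. For arbitrary $n$ we prove an explicit formula for all the groups $H^i(BPU_n;\mathbb Z)$ in terms of those for the prime powers dividing $n$. We also solve the topological period–index problem for finite CW complexes, for every period and every dimension.

## 1. Introduction

Cohomology is integral unless stated otherwise, and algebraic groups are over $\mathbb C$, so that $BPGL_n\simeq BPU_n$. We write $\nu_p$ for the $p$-adic valuation. Let $T\subset PGL_n$ be the diagonal torus and put
$$K_n=H^*(BT)^{S_n}=\mathbb Z[v_i-v_j: 1\le i,j\le n]^{S_n},\qquad |v_i|=2 .$$

### Previous results

For general $n$, the cohomology of $BPU_n$ was known only in low degrees. After work of Gu [G1] and Fan [F1], Fan, Zha, Zhang and Zhong [FZZZ] found the groups through degree 14 and the ring through degree 13. For odd $p$, Fan [F1] found the $p$-primary torsion in odd degrees $\le 2p+13$ and even degrees $\le 4p+8$. Crowley and Gu [CG1] identified the quotient by torsion with $K_n$.

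In all degrees, the integral cohomology was known for $n$ prime (classically for $n=2$, otherwise by Vistoli [Vi]) and for $n=4$ (Fan [F2]). The mod 2 cohomology was known for $n\equiv2 \pmod 4$ and $n=4$ (Kono–Mimura [KM], Toda [To]). The Chow ring was known for $n$ prime [Pa, Ve, Vi].

A principal motivation for these computations is the *topological period–index problem* [AW1]. Let $X$ be a finite connected CW complex and $\alpha\in H^3(X)$ a class of finite order $n$, called its *period*. Its *index* is the gcd of all $N$ such that $\alpha$ is the Brauer class of a $PU_N$-bundle. The problem is to find the sharp bound on the index in terms of $n$ and $\dim X$. Antieau and Williams [AW3, Theorem A] proved that
$$\dim X\le 2k+2\quad\Longrightarrow\quad \operatorname{ind}(\alpha)\ \text{ divides }\ M(n,k):=n^k\prod_{p\mid n}p^{\nu_p(k!)} . \tag{1}$$
This was known to be sharp for $k\le2$ [AW2] and for $k=3$ with $4\nmid n$ [G2]. Recently Crowley and Gu [CG2] proved sharpness for odd $n$ whose prime factors are all at least $k$.

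### New results

Suppose $n=pm$ with $p$ prime and $p\nmid m$. Define
$$\rho_p:K_n\to \mathbb F_p[\eta,s_1,\dots,s_m]/(s_1+\dots+s_m)$$
by substituting the $n$ elements $s_i+c\eta$ ($c\in\mathbb F_p$) for $v_1,\dots,v_n$. Let $I_p=\ker\rho_p$, and note that $p\in I_p$. Put $\epsilon_2=1$, and $\epsilon_p=0$ for odd $p$.

**Theorem 1.** *Let $\Sigma$ be the set of primes dividing $n$ exactly once. Let $n'$ be the product of the primes whose square divides $n$, so $n'=1$ if $n$ is squarefree.*

*(a) Let $p\in\Sigma$. Then $K_n/I_p$ is a polynomial ring over $\mathbb F_p$ on generators of degrees $2p^2-2p$ and $2lp^2$ for $2\le l\le n/p$. The $p$-primary torsion of $H^*(BPU_n)$ is killed by $p$ and has Poincaré series*
$$\frac{t^3+t^{2p+2}}{(1-t^{2p+2})(1-t^{2p^2-2p})\prod_{l=2}^{n/p}(1-t^{2lp^2})}. \tag{2}$$

*(b) After inverting $n'$, there is an isomorphism of graded rings*
$$H^*(BPU_n)\cong K_n[x_p,y_p:p\in\Sigma]\big/\big(I_px_p,\ I_py_p,\ x_p^2-\epsilon_py_p\big),$$
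*where $|x_p|=3$ and $|y_p|=2p+2$.*

*(c) After inverting $n'$, the cycle map $CH^*(BPGL_n)\to H^{\rm even}(BPU_n)$ is an isomorphism, and so $CH^*(BPGL_n)\cong K_n[y_p:p\in\Sigma]/(I_py_p)$.*

*(d) For $p\in\Sigma$, the ring $H^*(BPU_n;\mathbb F_p)$ is detected on two elementary abelian $p$-subgroups.*

For example, the 2-torsion and 3-torsion of $H^*(BPU_6)$ have Poincaré series
$$\frac{t^3}{(1-t^3)(1-t^4)(1-t^{16})(1-t^{24})}\quad\text{and}\quad\frac{t^3+t^8}{(1-t^8)(1-t^{12})(1-t^{36})}.$$
Part (b) shows that $H^*(BPU_n)\to K_n$ splits as a ring map for squarefree $n$, a problem raised in [CG1]. Part (d) proves Adams's detection conjecture for $PU_n$ at the odd primes in $\Sigma$. Fan [F3] has counterexamples with $p^2\mid n$.

The next theorem applies to all $n$. Fix a prime $p$ and an integer $e\ge1$. Let $\tau_n(t)$ be the series whose coefficient of $t^i$ is the number of cyclic summands $\mathbb Z/p^e$ of $H^i(BPU_n)$. Put
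$$\Pi_j(k)=\prod_{l=1}^{k/p^j}\frac1{1-t^{2lp^{2j}}}\quad\text{if }p^j\mid k,\qquad \Pi_j(k)=0\quad\text{otherwise}.$$

**Theorem 2.** *There are series $\theta_1,\theta_2,\ldots\in\mathbb Z[[t]]$, depending only on $p$ and $e$, such that for every $n$*
$$\tau_n=\sum_{j=1}^{\nu_p(n)}\theta_j\,\Pi_j(n).$$

Taking $n=p,p^2,\dots$ expresses the $\theta_j$ recursively through $\tau_p,\tau_{p^2},\dots$. The ranks of the groups $H^i(BPU_n)$ are those of $\mathbb Q[c_2,\dots,c_n]$. So the additive structure for every $n$ is determined by the prime-power case. With [Vi] and [F2], this gives every $H^i(BPU_n)$ whenever $n$ is divisible neither by 8 nor by the square of an odd prime.

**Theorem 3.** *Let $n\ge2$ and $k\ge1$. Let $Y$ be the mapping cone of*
$$g:\mathbb{CP}^k\to\mathbb{CP}^k,\qquad [z_0:\dots:z_k]\mapsto[z_0^n:\dots:z_k^n].$$
*Then $\dim Y=2k+1$, $H^3(Y)=\mathbb Z/n$, and every generator has index $M(n,k)$. Thus the bound (1) is sharp for all $n$ and $k$.*

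Theorem 3 corrects the smaller bound asserted in [G3] for $k=3$ and $4\mid n$; see §6, which is independent of §§2–5.

We do not compute the cohomology for prime powers other than primes and 4. As in [Vi], the rings are described in terms of the invariant ring $K_n$, for which we give no presentation.

The method adapts Karpenko's theory of upper motives [K2] to equivariant cohomology, and combines it with invariants modelled on the marks of a Burnside ring. The form of Theorem 1(b) follows Vistoli's for prime $n$. We use the prime case as input:

**(V)** *For $n=p$ prime, the cycle map is an isomorphism onto even cohomology, the map $H^*(BPU_p)\to K_p$ is onto, and the torsion is killed by $p$ with Poincaré series (2).*

For odd $p$ this is in [Vi, §3]. For $p=2$ it follows from $H^*(BSO_3)=\mathbb Z[p_1,W_3]/(2W_3)$ and $CH^*(BSO_3)=\mathbb Z[c_2,c_3]/(2c_3)$ [Pa]. Here $c_2\mapsto-p_1$, $c_3\mapsto W_3^2$, and $p_1$ restricts to $(v_1-v_2)^2$.

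## 2. Flag varieties and their summands

Fix $p$, and put $V=\mathbb C^n$, $G=PGL_n$ and $r=\nu_p(n)$. For a composition $\lambda$ of $n$ put
$$\tilde L_\lambda=\prod_i GL_{\lambda_i},\qquad L_\lambda=\tilde L_\lambda/\mathbb G_m\subset G,\qquad \nu(\lambda)=\min_i\nu_p(\lambda_i)\in\{0,\dots,r\}.$$
Let $Fl_\mu(W)$ be the variety of flags in $W$ whose successive quotients have dimensions $\mu_1,\mu_2,\dots$. These quotients form vector bundles $Q_1,Q_2,\dots$. Put $X_\lambda=Fl_\lambda(V)$. For a smooth $G$-variety $Z$ we have the standard identification
$$H^*_G(X_\lambda\times Z)=H^*_{L_\lambda}(Z). \tag{3}$$
The same holds for Chow rings, and for $GL_n$ and $\tilde L_\lambda$.

### Two geometric lemmas

Let $L=L_\lambda$. Let $W=W_1\oplus\dots\oplus W_k$ be a sum of representations of $\tilde L$ on which the scalars act by scalar multiplication, so that $L$ acts on $X=Fl_\mu(W)$. Consider matrices $A=(a_{ij})$ of nonnegative integers with row sums $\dim W_i$ and column sums $\mu_j$. Write $A_i$ for the $i$th row, and put
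$$Z_A=\prod_i Fl_{A_i}(W_i),\qquad c(A)=\sum_{i<i',\ j>j'}a_{ij}a_{i'j'} .$$
The following is the usual relative cell decomposition (see [K1]).

**Lemma 2.1.** *There are $L$-invariant algebraic correspondences inducing an isomorphism*
$$\bigoplus_A H^{*-2c(A)}(Z_A)\to H^*(X)$$
*in ordinary, $L$-equivariant and $\tilde L$-equivariant cohomology, and a surjection on $L$-equivariant Chow groups. This remains true after multiplying $X$ and all $Z_A$ by a smooth projective $L$-variety.*

*Proof.* Filter $W$ by the subspaces $W_i\oplus\dots\oplus W_k$. A flag in $W$ induces a flag on each graded piece $W_i$. Let $X_A$ be the locus where the induced flags have types $A_i$.

The $X_A$ are the orbits of the parabolic subgroup of $GL(W)$ preserving the filtration. The orbit $X_A$ has codimension $c(A)$, and $X_A\to Z_A$ is a tower of torsors under $L$-equivariant vector bundles. So pullback along it is bijective on equivariant Chow groups and on Borel–Moore homology, equivariant or not.

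Order the orbits so that each union $X_{\le A}$ is closed. The closure of the graph of $X_A\to Z_A$ in $Z_A\times X_{\le A}$ is an invariant correspondence, which lifts this pullback from $X_A$ to $X_{\le A}$. The localization sequences in homology therefore split, and those for Chow groups give surjectivity. An extra factor changes nothing. ∎

**Lemma 2.2.** *If $\nu(\lambda)\le\nu(\mu)$, then $CH^{\dim X_\mu}_{L_\lambda}(X_\mu)$ contains a class whose degree is prime to $p$.*

*Proof.* Put $d=p^{\nu(\lambda)}$ and choose $i$ with $\nu_p(\lambda_i)=\nu(\lambda)$. The group $L_\lambda$ acts on $Y=Gr(d,\mathbb C^{\lambda_i})$ through its $i$th block. Let $S$ be the tautological subbundle on $Y$. Scalars act trivially on $S^\vee\otimes Q_j$, so
$$c_{\rm top}(T_Y)\prod_j c_{\rm top}(S^\vee\otimes Q_j)^{(\mu_1+\dots+\mu_{j-1})/d}$$
is an $L_\lambda$-equivariant class on $Y\times X_\mu$.

On a fibre $X_\mu$, the product over $j$ restricts to $\prod_j c_{\rm top}(Q_j)^{\mu_1+\dots+\mu_{j-1}}$, which is the class of a point. So the degree is $\chi(Y)=\binom{\lambda_i}{d}$, which is prime to $p$ by Lucas's theorem. Push forward to $X_\mu$. ∎

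### Indecomposable summands

Let $D_L$ be the bounded constructible $L$-equivariant derived category of a point, with coefficients in the $p$-adic integers $\mathbb Z_p$ [BL]. An $L$-variety $X$ gives an object $C(X)$, the derived direct image of its constant sheaf. Put $\mathbf 1=C(\mathrm{pt})$, and write $\mathcal H^i$ for the cohomology of the underlying complex. We use the following standard facts.

- We have $\mathcal H^iC(X)=H^i(X;\mathbb Z_p)$ and $\operatorname{Hom}(\mathbf 1,C(X)[i])=H^i_L(X;\mathbb Z_p)$. A morphism inducing an isomorphism on $\mathcal H^*$ is an isomorphism.
- Equivariant correspondences between smooth projective varieties induce morphisms, and $C(X\times Y)=C(X)\otimes C(Y)$.
- Idempotents split and Hom groups are finitely generated over $\mathbb Z_p$. Hence the Krull–Schmidt theorem holds, and indecomposable objects have local endomorphism rings.
- Restriction $\operatorname{Res}:D_G\to D_L$ has a right adjoint $\operatorname{Ind}$, with $\operatorname{Ind}C(Y)=C(G\times^LY)$.

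Put $F_\lambda=C(X_\lambda)=\operatorname{Ind}_{L_\lambda}^G\mathbf 1$. Apply Lemma 2.1 to the decomposition of $V$ into the blocks of $L_\lambda$. This gives
$$\operatorname{Res}_{L_\lambda}F_\mu\cong\bigoplus_A C(Z_A)[-2c(A)],\qquad \operatorname{Ind}C(Z_A)\cong F_{\kappa(A)}, \tag{4}$$
where the composition $\kappa(A)$ lists the nonzero entries of $A$ row by row.

Let $\mathcal C\subset D_G$ consist of finite sums of shifts of direct summands of the $F_\lambda$. By (4), $F_\lambda\otimes F_\mu=\operatorname{Ind}\operatorname{Res}F_\mu$ lies in $\mathcal C$. So $\mathcal C$ is closed under tensor products. By Lemma 2.1 it contains $C(Fl_\mu(V^{\oplus N}))$ for all $\mu$ and $N$.

Since $\mathcal H^0F_\lambda=\mathbb Z_p$, a decomposition of $F_\lambda$ into indecomposables has exactly one term with $\mathcal H^0\ne0$. Call it $U_\lambda$.

**Proposition 2.3.** *Every indecomposable object of $\mathcal C$ is a shift of some $U_\lambda$. Moreover, $U_\lambda\cong U_\mu$ if $\nu(\lambda)=\nu(\mu)$.*

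*Proof.* Let $M$ be an indecomposable summand of some $F_\lambda$, cut out by an idempotent $\pi$. We induct on the least $i\ge0$ with $\mathcal H^iM\ne0$. If $i=0$ then $M\cong U_\lambda$.

Suppose $i>0$, so that $\mathcal H^0(\pi)=0$. Let $\pi':\operatorname{Res}_{L_\lambda}F_\lambda\to\mathbf 1$ be adjoint to $\pi$. It is $\operatorname{Res}\pi$ followed by the counit, so $\mathcal H^0(\pi')=0$. In (4) with $\mu=\lambda$, only the open orbit has $c(A)=0$. It corresponds to the diagonal matrix, for which $Z_A$ is a point. Thus
$$\operatorname{Res}F_\lambda\cong\mathbf 1\oplus F',$$
where $\operatorname{Ind}F'$ is a sum of objects $F_\kappa[-2c]$ with $c>0$.

The ring $\operatorname{End}(\mathbf 1)=\mathbb Z_p$ is detected by $\mathcal H^0$. So $\pi'$ vanishes on the summand $\mathbf 1$ and factors through $F'$. Since $\pi$ is the unit followed by $\operatorname{Ind}\pi'$, it factors through $\operatorname{Ind}F'$. By Krull–Schmidt, $M[2c]$ is a summand of some $F_\kappa$ with $c>0$. Its lowest cohomology is in degree $i-2c$, so the induction hypothesis applies.

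Now suppose $\nu(\lambda)=\nu(\mu)$. Multiplying by the class of Lemma 2.2 and integrating over $X_\mu$ gives a morphism $\operatorname{Res}_{L_\lambda}F_\mu\to\mathbf 1$ that is bijective on $\mathcal H^0$. Its adjoint $F_\mu\to F_\lambda$ is then also bijective on $\mathcal H^0$. By symmetry we get morphisms $U_\mu\to U_\lambda$ and $U_\lambda\to U_\mu$, both bijective on $\mathcal H^0$.

The homomorphism $\mathcal H^0:\operatorname{End}(U_\lambda)\to\mathbb Z_p$ is a surjection from a local ring, so it detects units. The same holds for $U_\mu$. Hence both composites are invertible. ∎

Let $\mathcal K$ be the Grothendieck group of $\mathcal C$ under direct sum, with $t$ acting as the shift $[-1]$. Proposition 2.3 shows that **$\mathcal K$ is generated by $r+1$ elements over $\mathbb Z[t^{\pm1}]$.**

## 3. Proof of Theorem 2

For $0\le j\le r$, put $d=p^j$ and define a $\mathbb Z[t^{\pm1}]$-linear map $\Phi_j:\mathcal K\to\mathbb Z[t^{\pm1}]$ by
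$$\Phi_j(M)=\sum_i\big(\text{multiplicity of }\mathbf 1[-i]\text{ as a summand of }\operatorname{Res}_{L_{(d,\dots,d)}}M\big)\,t^i .$$

**Lemma 3.1.** *For every composition $\mu$ of $nN$,*
$$\Phi_j\big(C(Fl_\mu(V^{\oplus N}))\big)=\frac{\prod_i\Pi_j(\mu_i)}{\Pi_j(nN)} .$$

*Proof.* Apply Lemma 2.1 to the decomposition of $V^{\oplus N}$ into $nN/d$ blocks of dimension $d$.

Let $\Gamma_j\cong(\mathbb Z/p)^{2j}$ be the image in $PGL_d$ of the Heisenberg group, which acts irreducibly on $\mathbb C^d$. Embed it diagonally in $L_{(d,\dots,d)}$. If $Z_A$ is not a point, it has no $\Gamma_j$-fixed point, by irreducibility. By the localization theorem, $H^*_{\Gamma_j}(Z_A;\mathbb Z_p)$ is then killed by a power of the Euler class of the reduced regular complex representation. That class is not nilpotent in $H^*(B\Gamma_j;\mathbb Z_p)$. So no shift of $\mathbf 1$ is a summand of $C(Z_A)$.

The variety $Z_A$ is a point exactly when each row of $A$ has a single nonzero entry, necessarily $d$. Such matrices exist only if $d$ divides every $\mu_i$. They correspond to words in which the letter $i$ occurs $\mu_i/d$ times, and $c(A)$ is $d^2$ times the number of inversions. The generating function of inversions is the $q$-multinomial coefficient. At $q=t^{2d^2}$ it is the stated expression. ∎

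For $M\in\mathcal C$, let $\tau(M)$ be the Laurent series counting the summands $\mathbb Z/p^e$ of $\operatorname{Hom}(\mathbf 1,M[i])$. This defines a $\mathbb Z[t^{\pm1}]$-linear map $\mathcal K\to\mathbb Q((t))$. The space of all such maps has dimension at most $r+1$ over $\mathbb Q((t))$.

By Lemma 3.1, $\Phi_j(F_{(p^i,\dots,p^i)})$ is nonzero exactly when $j\le i$. So $\Phi_0,\dots,\Phi_r$ are linearly independent, and hence form a basis of that space. We can therefore write
$$\tau=\sum_{j=0}^r\theta_{n,j}\,\Pi_j(n)\,\Phi_j\qquad\text{with }\theta_{n,j}\in\mathbb Q((t)). \tag{5}$$
Let $\tau_\lambda$ be the series counting the summands $\mathbb Z/p^e$ of $H^*(BL_\lambda)$. Evaluating (5) on $F_\lambda$ and using (3) gives
$$\tau_\lambda=\sum_{j=0}^r\theta_{n,j}\prod_i\Pi_j(\lambda_i). \tag{6}$$
For $\lambda=(1,\dots,1)$ the group $L_\lambda$ is a torus, so $\theta_{n,0}=0$.

It remains to show that $\theta_{n,j}=\theta_{p^j,j}$ whenever $p^j\mid n$. We induct on $j$. Put $d=p^j$ and $b=n-d$; we may assume $b>0$. Consider the $PGL_d$-variety
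$$Gr_N=Gr\big(b,(\mathbb C^d)^{\oplus N}\big).$$
It is the quotient by $GL_b$ of the space of injective linear maps $\mathbb C^b\to(\mathbb C^d)^{\oplus N}$. That space is open in a representation of $L_{(d,b)}$, and its complement has codimension $dN-b+1$. Also $L_{(d,b)}/GL_b=PGL_d$. Hence, for each $i$,
$$H^i(BL_{(d,b)})=H^i_{PGL_d}(Gr_N)\qquad\text{for }N\gg0. \tag{7}$$
The same holds for Chow groups, and for $\tilde L_{(d,b)}$ and $GL_d$.

By Lemma 3.1 for $PGL_d$, we have $\Phi_i(C(Gr_N))=\Pi_i(b)\Pi_i(dN-b)/\Pi_i(dN)$ for $i\le j$. This tends $t$-adically to $\Pi_i(b)$ as $N\to\infty$. So (5) for $PGL_d$ and (7) give the first equality below, and (6) gives the second:
$$\sum_{i\le j}\theta_{d,i}\,\Pi_i(d)\Pi_i(b)=\tau_{(d,b)}=\sum_{i\le j}\theta_{n,i}\,\Pi_i(d)\Pi_i(b).$$
The terms with $i<j$ agree by induction. Therefore $\theta_{n,j}=\theta_{d,j}$.

Put $\theta_j=\theta_{p^j,j}$. The theorem is now (6) for $\lambda=(n)$. Taking $n=p^j$ shows inductively that $\theta_j\in\mathbb Z[[t]]$, since $\Pi_j(p^j)$ is a unit of that ring. ∎

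For $n=pm$ with $p\nmid m$, Theorem 2 says that $\tau_n=\tau_p\,\Pi_1(n)/\Pi_1(p)$ for every $e$. With (V), this proves the assertion about torsion in Theorem 1(a).

## 4. The cycle map

In this section all cohomology and Chow groups are localized at $p$.

**Proposition 4.1.** *If $p^2\nmid n$, then $CH^*(BG)\to H^{\rm even}(BG)$ is bijective and $H^*(BG)\to K_n$ is onto.*

The second assertion is a case of the theorem of [CG1]; our argument proves both together.

*Proof.* For $L=L_\lambda$ and a smooth projective $L$-variety $X$, call the pair $(L,X)$ *good* if

- the cycle map $CH^*_L(X)\to H_L^{\rm even}(X)$ is bijective, and
- the map $H^*_L(X)\to H^*_{\tilde L}(X)$ has torsion-free cokernel.

The image of $H^*(BG)$ in $H^*(BGL_n)$ lies in $K_n$ and has finite index there in each degree. So it suffices to show that $(G,\mathrm{pt})$ is good. We use three rules.

1. $(G,X_\lambda\times Z)$ is good if and only if $(L_\lambda,Z)$ is good. This is (3).
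2. If $\nu(\lambda)\le\nu(\mu)$ and $(L_\lambda,Z\times X_\mu)$ is good, then so is $(L_\lambda,Z)$. Indeed, by Lemma 2.2 and the projection formula, both maps for $Z$ are retracts of the maps for $Z\times X_\mu$.
3. In Lemma 2.1, if every $(L,Z_A)$ is good, then so is $(L,X)$. The second condition is immediate. For the first, the composite $\bigoplus CH_L^*(Z_A)\to CH_L^*(X)\to H_L^{\rm even}(X)$ is bijective and its first map is onto.

The pair $(T,\mathrm{pt})$ is good, since $\mathbb Z[v_i-v_j]$ is an additive summand of $\mathbb Z[v_1,\dots,v_n]$. By rule 3, $(T,Z)$ is good for every product $Z$ of flag varieties of $V$. Applying rule 1 twice shows that $(L_\lambda,Z\times X_{(1,\dots,1)})$ is good. Rule 2 then gives
$$(L_\lambda,Z)\text{ is good whenever }\nu(\lambda)=0. \tag{8}$$
This settles the case $p\nmid n$. The case $n=p$ is (V).

Let $n=pm$ with $m>1$ prime to $p$. Apply Lemma 2.1 to $PGL_p$ acting on $Gr_N=Gr(n-p,(\mathbb C^p)^{\oplus N})$, with each $W_i=\mathbb C^p$. Each $Z_A$ is a product of Grassmannians of $\mathbb C^p$. If it is a point, it is good by (V). Otherwise it has a factor $X_{(a,p-a)}$ with $0<a<p$, and it is good by rule 1 and (8).

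So $(PGL_p,Gr_N)$ is good for all $N$. By (7), $(L_{(p,n-p)},\mathrm{pt})$ is good. By rules 1 and 2, so is $(G,\mathrm{pt})$. ∎

This proves the first assertion of Theorem 1(c). The second will follow from (b).

## 5. The ring structure

Let $n=pm$ with $p\nmid m$, and write $V=\mathbb C^p\otimes\mathbb C^m$. Let $\zeta=e^{2\pi i/p}$. Let $\Gamma\cong(\mathbb Z/p)^2$ be the subgroup of $PGL_p$ generated by the cyclic permutation matrix and by $\gamma=\operatorname{diag}(1,\zeta,\dots,\zeta^{p-1})$. Let $D\subset SL_m$ be the group of diagonal matrices of order dividing $p$. Then $E=\Gamma\times D$ is an elementary abelian subgroup of $G$. We study
$$\operatorname{res}:H^*(BG)\to H^*(BE;\mathbb F_p).$$

Let $a,b\in H^1(B\Gamma;\mathbb F_p)$ be dual to the two generators, with $b$ dual to $\gamma$. Put $\xi=\beta a$ and $\eta=\beta b$. Let $s_i$ be the first Chern class of the $i$th diagonal character $\chi_i$ of $D$. Then $H^*(BE;\mathbb F_p)$ is free over the polynomial ring
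$$S=\mathbb F_p[\xi,\eta,s_1,\dots,s_m]/(s_1+\dots+s_m).$$
The polynomial
$$\phi(X)=\prod_{\ell\in\mathbb F_p\xi+\mathbb F_p\eta}(X+\ell)$$
is additive in $X$. Write $-h$ for its coefficient of $X^p$. Put $z_i=\phi(s_i)$, so that $\sum z_i=0$. Let $g_l$ be the $l$th elementary symmetric polynomial in $z_1,\dots,z_m$. Finally put
$$\sigma=\beta(ab),\qquad f=\xi^p\eta-\xi\eta^p,$$
$$R=\mathbb F_p[h,g_2,\dots,g_m],\qquad B=R[f]\oplus\sigma R[f].$$
We have $\sigma^2=\epsilon_pf$, so $B$ is a subring of $H^*(BE;\mathbb F_p)$.

Modulo $\xi$ we have $h=\eta^{p^2-p}$ and $z_i=(s_i^p-\eta^{p-1}s_i)^p$. So the $m$ homogeneous elements $h,g_2,\dots,g_m$ have only the origin as a common zero in the $m$-dimensional affine space $\operatorname{Spec}S/(\xi)$. They are therefore algebraically independent there. Thus $R$ is a polynomial ring and embeds in $S/(\xi)$.

Since $f$ is a nonzero multiple of $\xi$, it is transcendental over $R$. Hence
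$$B\cong R[x,y]/(x^2-\epsilon_py),\qquad \sigma\leftrightarrow x,\quad f\leftrightarrow y. \tag{9}$$
The ideal $B^+=(\sigma,f)$ has Poincaré series (2).

**Proposition 5.1.** *The image of $\operatorname{res}$ is $B$. It maps the ideal $J_p$ of $p$-primary torsion isomorphically onto $B^+$.*

*Proof.* **Step 1: $\sigma$ and $f$ come from $J_p$.** The group $H^3(BG)=\mathbb Z/n$ is generated by the obstruction to lifting a projective representation to a linear one. The action of $D$ is linear, while that of $\Gamma$ does not lift. So the obstruction for $E$ is pulled back from a nonzero element of $H^3(B\Gamma)=\mathbb Z/p$, and it reduces to a nonzero multiple of $\sigma$.

Thus some $x\in J_p$ has $\operatorname{res}x=\sigma$. Let $y=x^2$ if $p=2$. For odd $p$, let $y$ be the integral Bockstein of $P^1(x \bmod p)$. In both cases $y\in J_p$ and $\operatorname{res}y=f$.

**Step 2: $R$ lies in the image.** Choose an integer $m'$ with $mm'\equiv1\pmod p$. On $X=X_{(p,\dots,p)}$ consider the $G$-equivariant classes
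$$u_0=-c_{p^2-p}(Q_1^\vee\otimes Q_1),\qquad u_i=m'\sum_{j=1}^m c_{p^2}(Q_j^\vee\otimes Q_i)\quad(1\le i\le m).$$
The subspaces $\mathbb C^p\otimes\chi_i$ are pairwise non-isomorphic irreducible representations of the preimage of $E$ in $GL_n$. So $X^E$ is finite and indexed by $w\in S_m$, with $Q_i=\mathbb C^p\otimes\chi_{w(i)}$ at the point $w$.

Now $\operatorname{End}(\mathbb C^p)$ is the regular representation of $\Gamma$. At $w$, the top Chern class of $Q_j^\vee\otimes Q_i$ is therefore
$$\phi(s_{w(i)}-s_{w(j)})=z_{w(i)}-z_{w(j)} .$$
It follows that $u_i$ restricts to $z_{w(i)}$ for $i\ge1$, and $u_0$ restricts to $h$. The tangent space at $w$ has Euler class $\prod_{i<j}(z_{w(j)}-z_{w(i)})$.

Let $\Psi(u_0;u_1,\dots,u_m)$ be an integer polynomial symmetric in its last $m$ variables. The localization formula and the Vandermonde determinant give
$$\operatorname{res}\int_X\Psi\prod_{i=1}^m u_i^{\,i-1}
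=\Psi(h;z)\sum_{w\in S_m}\frac{\prod_i z_{w(i)}^{\,i-1}}{\prod_{i<j}(z_{w(j)}-z_{w(i)})}=\Psi(h;z).$$
The denominators are not zero divisors, so the equality of the outer terms holds in $H^*(BE;\mathbb F_p)$. Hence $R$ lies in the image.

**Step 3: counting.** By Steps 1 and 2, the image contains $B$, and $\operatorname{res}(J_p)\supset B^+$. By §3, $J_p$ is an $\mathbb F_p$-vector space with the same Poincaré series as $B^+$. So $\operatorname{res}$ maps $J_p$ isomorphically onto $B^+$.

Classes of odd degree are torsion, so they restrict into $B^+$. If $c$ has even degree, then $f\operatorname{res}(c)=\operatorname{res}(yc)$ lies in the even part of $B^+$, which is $fR[f]$. Since $f$ is not a zero divisor, $\operatorname{res}(c)\in R[f]$. ∎

### Completion of the proof of Theorem 1

**(a)** Restrict further to $\langle\gamma\rangle\times D$, which lies in $T$. On $B$, this restriction kills $B^+$ and is injective on $R$. On $K_n$, it is the map $\rho_p$. By Propositions 4.1 and 5.1, the images of $B$ and of $K_n$ both equal the image of $H^*(BG)$. Hence
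$$K_n/I_p\cong B/B^+\cong R, \tag{10}$$
compatibly with the maps from $H^*(BG)$. This finishes (a).

**(b)** Write $B_p$ and $R_p$ for the rings attached to $p\in\Sigma$, and invert $n'$ throughout. There is no torsion at primes not dividing $n$, because $BSU_n\to BPU_n$ is a cohomology isomorphism at such primes. So, by Proposition 4.1, $H^*(BG)\to K_n$ is onto with kernel $\bigoplus_{p\in\Sigma}J_p$.

By (10) we have a ring map
$$H^*(BG)\longrightarrow K_n\times_{\prod_p R_p}\prod_pB_p .$$
Both sides surject onto $K_n$. The induced map of kernels is $\bigoplus J_p\to\prod B_p^+$, which is bijective by Proposition 5.1. So the ring map is an isomorphism. By (9) and (10), the fibre product is the ring stated in (b). In that presentation, products of generators belonging to different primes vanish because $p\in I_p$.

**(d)** Let $c\in H^*(BG;\mathbb F_p)$ vanish on $E$ and on the $p$-torsion subgroup $T[p]$. Its integral Bockstein lies in $J_p$ and is killed by $\operatorname{res}$, so it is zero. Thus $c$ lifts to an integral class $\tilde c$.

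The map $H^*(BT;\mathbb F_p)\to H^*(BT[p];\mathbb F_p)$ is injective. So the image of $\tilde c$ is divisible by $p$ in $H^*(BT)$, and hence in $K_n$. By Proposition 4.1 we can write, $p$-locally, $\tilde c=pc'+c''$ with $c''\in J_p$. Then $\operatorname{res}c''=0$, so $c''=0$ and $c=0$. ∎

## 6. Proof of Theorem 3

The proof uses integrality of the Chern character. A related integrality condition underlies the Hodge-theoretic index of Hotchkiss [Ho] and de Jong–Perry [dJP].

Let $u\in H^2(\mathbb{CP}^k)$ be the hyperplane class, so that $g^*u=nu$. Let $\iota:\mathbb{CP}^k\to Y$ be the inclusion. The exact sequence of the mapping cone gives $H^2(Y)=0$ and $H^3(Y)=\mathbb Z/n$. For every $N$, both maps
$$H^3(Y)\xleftarrow{\ \delta\ }H^2(Y;\mathbb Z/N)\xrightarrow{\ \iota^*\ }H^2(\mathbb{CP}^k;\mathbb Z/N) \tag{11}$$
are injective. For the Bockstein $\delta$ this is because $H^2(Y)=0$. For $\iota^*$ it is because $H^1(\mathbb{CP}^k;\mathbb Z/N)=0$.

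Let $P$ be a $PU_N$-bundle on $Y$ whose Brauer class $\alpha$ has order $n$. We show that $M(n,k)$ divides $N$.

Since $H^3(\mathbb{CP}^k)=0$, the bundle $\iota^*P$ is the projectivization of a vector bundle $W$ of rank $N$. The map $\iota g$ is null-homotopic, so $g^*W$ is projectively trivial. Thus $g^*W\cong\mathcal O(a)^{\oplus N}$ for some integer $a$. On rational cohomology $g^*$ is the automorphism $u\mapsto nu$, so
$$\operatorname{ch}(W)=Ne^{au/n}. \tag{12}$$

Let $\omega\in H^2(Y;\mathbb Z/N)$ be the obstruction to lifting $P$ to $SU_N$. Up to sign, $\delta\omega=\alpha$, and $\iota^*\omega$ is the reduction of $c_1(W)=(Na/n)u$. By (11), the integer $Na/n$ has order $n$ in $\mathbb Z/N$. This means that $\gcd(a,n)=1$.

We have $K^0(\mathbb{CP}^k)=\mathbb Z[z]/(z^{k+1})$, where $\operatorname{ch}(1+z)=e^u$. By (12), $[W]=N(1+z)^{a/n}$. The coefficient of $z^k$ must be an integer:
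$$N\binom{a/n}{k}=N\,\frac{a(a-n)\cdots(a-(k-1)n)}{n^k\,k!}\in\mathbb Z .$$
Every factor $a-jn$ is prime to $n$. So $\nu_p(N)\ge k\nu_p(n)+\nu_p(k!)$ for each prime $p\mid n$, which says that $M(n,k)\mid N$.

Thus $M(n,k)$ divides $\operatorname{ind}(\alpha)$. The reverse divisibility is (1). ∎

**Corollary.** *The least exponent $c$ such that $\operatorname{ind}(\alpha)\mid\operatorname{per}(\alpha)^c$ on all finite complexes of dimension at most $2k+2$ is $k+\nu_2(k!)$. The same holds for dimension at most $2k+1$.*

*Proof.* We have $\nu_p(k!)\le\nu_2(k!)$ for every $p$, so $M(n,k)$ divides $n^{k+\nu_2(k!)}$. Equality holds for $n=2$. ∎

**Remark.** Theorem 3 agrees with the sharp values in [AW2], [G2] and [CG2] cited in §1. It contradicts the bound $\gcd(3,n)\,n^3$ asserted in [G3] for 8-complexes when $4\mid n$. For $n=4$ and $k=3$, the coefficient above is $Na(a-4)(a-8)/384$ with $a$ odd. This forces $128\mid N$, whereas that bound is 64.

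The gap appears to be assertion (Y.2) in §4 of the arXiv version of [G3]. It concerns a space whose sixth Postnikov stage is a $K(\mathbb Z,6)$-fibration over $K(\mathbb Z/n,2)$. It states that $H^6(-;\mathbb F_2)$ is generated by classes from the base and the reduction of an integral class. This fails if the $k$-invariant is $n/2$ times a generator, because that class is nonzero but vanishes mod 2. That is the case the argument there needs to exclude.
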